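\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator*{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cube}{\{\pm1\}^n}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\eps}{\epsilon}

\title{Gaussian Partitioning and Monochromatic Regular Simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We adapt the Gaussian partitioning method of Diakonikolas, Iakovidis, Kane, and Ma from learning theory to Euclidean Ramsey theory. We split an exponentially sparse subset of the cube into cells on which inner products obey a Gaussian local limit theorem. We use these cells to find many points at equal pairwise distances, at a density that does not depend on the number of points. We obtain three results.
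\begin{itemize}
\item \textbf{Monochromatic Regular Simplices.} There is an absolute constant $\gamma>0$ such that, for every $k$ and all large $n$, every coloring of $\R^n$ with at most $(1+\gamma)^n$ colors contains $k$ points of one color at pairwise distance $1$. The best previous base was $1.239^{1/k}$, which tends to $1$.
\item \textbf{Weak Sunflowers.} Every family of at least $(2-\gamma)^n$ subsets of $[n]$ contains $\Omega(\sqrt{n/\log n})$ sets whose pairwise intersections all have the same size. Previous bounds for $k$ sets had base $2-O(1/k)$.
\item \textbf{Orthogonal Vectors.} For $k\le\gamma\sqrt{n/\log n}$, the largest measure of a subset of $\mathbb S^{n-1}$ without $k$ pairwise orthogonal vectors is $\exp(-\Theta(n/k))$. This order was known for $k\ge\sqrt n$ and for bounded $k$.
\end{itemize}
\end{abstract}

\section{Introduction}

Many problems in extremal geometry ask for a rigid configuration inside a set of density $e^{-cn}$. A natural approach is to choose the points one at a time. Each choice restricts the remaining candidates to a sphere around the chosen point, and the known estimates charge an exponential factor for this restriction. The density that can be tolerated therefore worsens as the configuration grows. For regular simplices, it has remained open whether this deterioration is real.

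We show that it is not. Our starting point is the Gaussian partitioning primitive of~\cite{DIKM}. There, a distribution that is smooth with respect to a Gaussian is split into cells that look Gaussian in all but a few directions, so that Gaussian estimates can be applied cell by cell. We prove a version of this principle for the discrete cube. Inside a cell, an exact distance constraint costs only a polynomial factor, provided that the distance is typical for that cell.

Section~\ref{sec:intro-part} describes the partition and the resulting estimate for exact inner products. Section~\ref{sec:intro-app} presents the applications.

\subsection{Partitioning Smooth Distributions on the Cube}\label{sec:intro-part}

For a distribution $\nu$ on $\cube$, let $m(\nu)$ be its mean. An inequality between distributions is meant pointwise.

\begin{definition}[Deficiency]
The \emph{deficiency} of $\nu$ is $\Lambda(\nu)=\ln(2^n\max_x\nu(x))$.
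\end{definition}

A set of density $e^{-L}$ carries a uniform distribution of deficiency $L$. In the language of~\cite{DIKM}, $\nu$ is $(1,e^{-\Lambda(\nu)})$-smooth with respect to the uniform distribution.

\begin{definition}[Regular Cell]\label{def:regular}
A distribution $\nu$ is \emph{$K$-regular} if, for every $a\ge0$ and every distribution $\rho\le e^a\nu$,
\[
|m(\rho)-m(\nu)|^2\le 2K(1+a).
\]
\end{definition}

A $K$-regular cell has, in every direction, essentially the tails of a Gaussian of variance $K$ around its own mean.

\begin{theorem}[Partitioning; Informal Version of Theorem~\ref{thm:part}]
For every $K>1$, each distribution $\nu$ on $\cube$ is a finite mixture of $K$-regular cells whose average deficiency is at most $\frac K{K-1}\Lambda(\nu)$.
\end{theorem}

Repeated use of this partition gives our main tool. A \emph{parity class} is one of the two sets on which $\prod_ix_i$ is constant. If $x$ and $y$ each range over a parity class, then $x\cdot y$ is constant modulo $4$. We call the integers in this residue class \emph{admissible}.

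\begin{theorem}[Exact Inner Products]\label{thm:local}
There is a constant $c_0\in(0,1/100)$ such that the following holds for all large $n$. Let $x\sim\nu$ and $y\sim\nu'$ be independent, where $\nu$ and $\nu'$ are each supported in a parity class and have deficiency at most $c_0n$. Let $t$ be admissible, and suppose that $V=\E(x\cdot y-t)^2\le(c_0n)^2$. Then
\[
\Pr[x\cdot y=t]\ge c_0\,n^{-1/2}e^{-8V/n}.
\]
\end{theorem}

The deficiency does not appear in the conclusion. If $x\cdot y$ is within $o(n)$ of $t$ in mean square, then the exact value $t$ has probability $e^{-o(n)}$, even when both distributions are exponentially sparse. The counting version of the Frankl--R\"odl theorem~\cite{FR87} loses a factor $e^{-\delta n}$, where $\delta$ is small only if the deficiency is a small multiple of $n$.

\paragraph{Comparison with~\cite{DIKM}.}
We take from that work the plan of refining a smooth distribution until its cells are nearly Gaussian, the use of a potential to pay for refinement, and the use of thin slabs to freeze constrained coordinates. We do not use its theorem as a black box. It matches a bounded number of moments by an efficient algorithm, whereas we need moments of order up to $\Omega(n)$ and do not need efficiency. Our cells are mixture components rather than polyhedra, and we impose only an upper bound on their moments. The geometry of the cube supplies the matching lower bound.

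\subsection{Applications in Geometry and Combinatorics}\label{sec:intro-app}

\subsubsection{Monochromatic Regular Simplices}

Let $\chi_k(\R^n)$ be the least number of colors in a coloring of $\R^n$ in which no color class contains $k$ points at pairwise distance $1$. Color classes need not be measurable. For $k=2$ this is the chromatic number of $\R^n$, which lies between $(1.239+o(1))^n$ and $(3+o(1))^n$~\cite{FW,Rai,LR}.

Frankl and R\"odl~\cite{FR87,FR90} proved that $\chi_k(\R^n)\ge(1+\gamma_k)^n$ for some $\gamma_k>0$ and all large $n$. The best bound known to us, due to Kupavskii, Sagdeev, and Zakharov~\cite{KSZ}, is $(1.239^{1/k}+o(1))^n$. This base tends to $1$, while the base in the upper bound of Prosanov~\cite{Pro} tends to $1+\sqrt2$. We show that the true base stays bounded away from $1$.

\begin{theorem}[Monochromatic Regular Simplices]\label{thm:ramsey}
There is an absolute constant $\gamma>0$ such that $\chi_k(\R^n)>(1+\gamma)^n$ for all large $n$ and all $2\le k\le\exp(\gamma\sqrt{\ln n})$.
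\end{theorem}

Since $\chi_k\le\chi_2$, we get $\ln\chi_k(\R^n)=\Theta(n)$ uniformly in this range. We have not optimized $\gamma$, and the earlier bounds remain better for small $k$. Theorem~\ref{thm:ramsey} follows from a density statement.

\begin{theorem}[Equidistant Points in the Cube]\label{thm:density}
There is an absolute constant $c>0$ such that the following holds for all large $n$. Let $2\le k\le\exp(c\sqrt{\ln n})$, and let $0\le t\le cn$ satisfy $t\equiv n\pmod 4$. Every subset of $\cube$ of density at least $\exp(-c(t+n/k))$ contains $k$ points whose pairwise inner products all equal $t$.
\end{theorem}

The exponent is optimal up to the value of $c$. The average of $k$ such points has squared norm at most $t+n/k$. Hence they cannot all lie in the set $\{x:\sum_ix_i>\sqrt{n(t+n/k)}\}$, which has density $\exp(-O(t+n/k))$.

\subsubsection{Weak Sunflowers}

A \emph{weak $k$-sunflower} consists of $k$ distinct sets whose pairwise intersections all have the same size~\cite{EMR,ES}. Frankl and R\"odl~\cite{FR87} showed that a family of subsets of $[n]$ without one has size at most $(2-\gamma_k)^n$. The best bounds known to us are $(1.837+o(1))^n$ for $k=3$~\cite{Nas} and $(2\cdot1.207^{-1/k}+o(1))^n$ in general~\cite{KSZ}.

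\begin{theorem}[Weak Sunflowers]\label{thm:sunflower}
There is an absolute constant $\gamma>0$ such that, for all large $n$, every family of at least $(2-\gamma)^n$ subsets of $[n]$ contains a weak $k$-sunflower with $k=\lfloor\gamma\sqrt{n/\ln n}\rfloor$.
\end{theorem}

\subsubsection{Orthogonal Vectors on the Sphere}

The cap $\{x\in\mathbb S^{n-1}:x_1>1/\sqrt k\}$ has measure $\exp(-O(n/k))$ and contains no $k$ pairwise orthogonal vectors. Zakharov~\cite{Zak} proved that any set with the latter property has measure at most $\exp(-\Omega(\min\{\sqrt n,n/k\}))$. For fixed $k$, exponential bounds appear in~\cite{FR87,CSOSV}. We show that the cap has the right exponent below the $\sqrt n$ threshold as well, apart from a window of width $O(\sqrt{\ln n})$ on the multiplicative scale.

\begin{theorem}[Orthogonal Vectors]\label{thm:sphere}
There is an absolute constant $\gamma>0$ such that, for all large $n$ and $2\le k\le\gamma\sqrt{n/\ln n}$, every subset of $\mathbb S^{n-1}$ of normalized measure at least $e^{-\gamma n/k}$ contains $k$ pairwise orthogonal vectors.
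\end{theorem}

\subsection{Detailed Overview of Techniques}

\paragraph{Constructing the Partition.}
We minimize the average of $\Lambda(\nu)-|m(\nu)|^2/(2K)$ over all decompositions. A cell that is not regular can be split so as to lower this potential. Partitioning never increases the average potential, so we can repeat it many times without compounding the loss.

\paragraph{Exact Inner Products.}
Call $m(\nu)\cdot m(\nu')$ the \emph{center} of a pair of cells. For $(1+\delta)$-regular cells, Mehler's formula turns the one-sided tail bound into a two-sided approximation of the Laplace transform of $x\cdot y$. This gives a local limit theorem within $O(\sqrt n)$ of the center. To reach a more distant target, we tilt the pair by $e^{\pm x\cdot y/\sqrt n}$. The tilted law is a mixture of products, which we partition again. The centers then drift toward the target, and the potential controls the accumulated deficiency.

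\paragraph{From Pairs to Cliques.}
We choose the points greedily inside regular cells. After the components along the means are frozen, conditioning on events of probability $e^{-a}$ moves inner products by only $O(a+\sqrt n)$. By Theorem~\ref{thm:local}, the next constraint then adds only $O(a^2/n+\ln n)$ to $a$. This suffices when we may choose the common distance, as for weak sunflowers.

\paragraph{Prescribing the Side Length.}
For a prescribed inner product $t$, we need $k$ cells whose pairwise centers are within $O(n/k)$ of $t$. We approach $t$ from below. The danger is that conditioning concentrates the distribution on one small cluster, so that its mean jumps past the target. We prevent this with two levels of partition. Every inner cell is pushed in a common direction, and the weights of the inner cells are left almost unchanged.

\subsection{Related Work}

Euclidean Ramsey theory originates in~\cite{EGMRSS}. Building a simplex vertex by vertex is standard; see~\cite{FR87,Zak}. Gaussian partitioning~\cite{DIKM} grew out of the logconcave partitioning of~\cite{DKM}.

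Related decompositions appear in communication complexity. They include the min-entropy decomposition of~\cite{GLMWZ} and the Gaussian cleanup of~\cite{GSTW}. The closest is that of Wang~\cite{Wang}, who splits dense Gaussian sets into components that are subgaussian in every direction. Eldan~\cite{Eld} gives decompositions with small covariance at a small entropy cost. Our variational proof is a min-entropy form of the optimality condition in rate--distortion theory~\cite{Ber}. The product decomposition in Lemma~\ref{lem:step} is the Edwards--Sokal expansion~\cite{EdS}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:part} constructs the partition. Section~\ref{sec:local} proves Theorem~\ref{thm:local}. Section~\ref{sec:clique} proves Theorems~\ref{thm:sunflower} and~\ref{thm:sphere}. Section~\ref{sec:tune} proves Theorems~\ref{thm:density} and~\ref{thm:ramsey}.

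\section{Preliminaries and Notation}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm, $U$ for the uniform distribution on $\cube$, and $\nu|E$ for $\nu$ conditioned on $E$. The letter $C$ and the notation $O(\cdot)$ stand for absolute constants. Throughout, $n$ exceeds a sufficiently large absolute constant. Two points of the same parity class satisfy $x\cdot y\equiv n\pmod4$.

\begin{fact}\label{fact:mean}
Every distribution $\nu$ on $\cube$ satisfies $|m(\nu)|^2\le2\Lambda(\nu)$.
\end{fact}
\begin{proof}
With $m=m(\nu)$, Jensen's inequality gives $|m|^2\le\ln\E_\nu e^{m\cdot x}\le\Lambda(\nu)+\ln\E_Ue^{m\cdot x}\le\Lambda(\nu)+|m|^2/2$.
\end{proof}

\begin{fact}[Mehler's Formula]\label{fact:mehler}
Let $h_\alpha$ be the orthonormal Hermite polynomials for the standard Gaussian on $\R^n$. For $X,Y\in\R^n$ and complex $|\zeta|<1$,
\[
\mathcal K_\zeta(X,Y):=\sum_\alpha\zeta^{|\alpha|}h_\alpha(X)h_\alpha(Y)
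=(1-\zeta^2)^{-n/2}\exp\left(\frac{2\zeta\,X\cdot Y-\zeta^2(|X|^2+|Y|^2)}{2(1-\zeta^2)}\right),
\]
and the series converges absolutely.
\end{fact}

\section{Partitioning into Regular Cells}\label{sec:part}

For a reference distribution $P$, a parameter $K\ge1$, and $\nu$ with $\supp\,\nu\subseteq\supp\,P$, define
\[
\Lambda_P(\nu)=\ln\max_{x\in\supp P}\frac{\nu(x)}{P(x)},
\qquad
\Phi_{P,K}(\nu)=\Lambda_P(\nu)-\frac{|m(\nu)|^2}{2K}.
\]
By Fact~\ref{fact:mean},
\begin{equation}\label{eq:potential}
(1-1/K)\Lambda(\nu)\le\Phi_{U,K}(\nu)\le\Lambda(\nu).
\end{equation}

\begin{theorem}[Partitioning]\label{thm:part}
Every such $\nu$ is a finite mixture $\sum_ip_i\nu_i$, with $p_i>0$, of $K$-regular distributions satisfying $\sum_ip_i\Phi_{P,K}(\nu_i)\le\Phi_{P,K}(\nu)$. In particular:
\begin{enumerate}
\item[(i)] For $K>1$, there is such a mixture with $\sum_ip_i\Lambda(\nu_i)\le\frac K{K-1}\Lambda(\nu)$.
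\item[(ii)] There is a $K$-regular distribution $\rho\le e^{n/(2K)}\nu$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\Phi=\Phi_{P,K}$. This function is continuous on the simplex of distributions on $\supp\,P$, so the convex hull of its graph is compact. Hence some finite mixture $\nu=\sum_ip_i\nu_i$ minimizes $\sum_ip_i\Phi(\nu_i)$, and the minimum is at most $\Phi(\nu)$.

Fix $i$ and a distribution $\rho\le e^a\nu_i$. For $0<\eta<e^{-a}$, write $\nu_i=\eta\rho+(1-\eta)\rho'$. Then $\rho'$ is a distribution and $\rho'\le\nu_i/(1-\eta)$. Therefore
\begin{align*}
\eta\Lambda_P(\rho)+(1-\eta)\Lambda_P(\rho')
&\le\Lambda_P(\nu_i)+\eta a+(1-\eta)\ln\tfrac1{1-\eta}\le\Lambda_P(\nu_i)+\eta(a+1),\\
\eta|m(\rho)|^2+(1-\eta)|m(\rho')|^2&\ge|m(\nu_i)|^2+\eta|m(\rho)-m(\nu_i)|^2.
\end{align*}
Minimality gives $\Phi(\nu_i)\le\eta\Phi(\rho)+(1-\eta)\Phi(\rho')$. Together these inequalities yield $|m(\rho)-m(\nu_i)|^2\le2K(1+a)$, so $\nu_i$ is $K$-regular.

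For (i), take $P=U$ and use \eqref{eq:potential}. For (ii), take $P=\nu$. Then $\Phi(\nu)\le0$, so some cell $\rho$ has $\Lambda_\nu(\rho)\le|m(\rho)|^2/(2K)\le n/(2K)$.
\end{proof}

We record two consequences of regularity.

\begin{lemma}[Directional Tails]\label{lem:tails}
Let $\nu$ be $K$-regular, let $x\sim\nu$, and put $X=x-m(\nu)$. For every unit vector $v$ and every $u\ge0$,
\[
\Pr[v\cdot X\ge u]\le e^{1-u^2/(2K)},\qquad\E(v\cdot X)^2\le11K.
\]
If $K\le2$, then for every $w\in\R^n$,
\[
\E e^{w\cdot X}\le(1+10|w|)\,e^{K|w|^2/2}\le10\,e^{2|w|^2}.
\]
\end{lemma}

\begin{proof}
Conditioning on $\{v\cdot X\ge u\}$ moves the mean by at least $u$, so Definition~\ref{def:regular} gives the tail bound. Integrating it gives $\E(v\cdot X)^2\le4eK$. It also gives
\[
\E e^{w\cdot X}\le1+\int_0^\infty|w|\,e^{|w|u}e^{1-u^2/(2K)}\,du\le1+e\sqrt{2\pi K}\,|w|\,e^{K|w|^2/2}.
\]
Finally, $e\sqrt{4\pi}<10$ and $1+10|w|\le10e^{|w|^2}$.
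\end{proof}

\begin{lemma}[Inner Products after Conditioning]\label{lem:second}
Let $\nu,\nu'$ be $2$-regular with means $m,m'$. Let $x\sim\rho$ and $y\sim\rho'$ be independent, where $\rho\le e^a\nu$ and $\rho'\le e^a\nu'$. Then
\[
\E\big((x-m)\cdot(y-m')\big)^2\le C(n+a^2).
\]
\end{lemma}

\begin{proof}
Put $X=x-m$ and $S=\E_\rho XX^\top$, and define $S'$ likewise. The left side equals $\mathrm{tr}(SS')\le\|S\|_F\|S'\|_F$.

Let $\Pi$ be an orthogonal projection of rank $r\ge1$, and let $g$ be a standard Gaussian vector. By Lemma~\ref{lem:tails},
\[
\E_\nu e^{|\Pi X|^2/16}=\E_g\E_\nu e^{\Pi g\cdot X/\sqrt8}\le10\,\E_ge^{|\Pi g|^2/4}=10\cdot2^{r/2}.
\]
Jensen's inequality and $\rho\le e^a\nu$ give $\mathrm{tr}(\Pi S)\le16a+43r$. Hence the $r$-th largest eigenvalue of $S$ is at most $43+16a/r$, and $\|S\|_F^2\le C(n+a^2)$. The same holds for $S'$.
\end{proof}

\section{Exact Inner Products via Partitioning}\label{sec:local}

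In this section $\delta>0$ is a sufficiently small absolute constant. The constants $C$ and $O(\cdot)$ do not depend on $\delta$, and $n$ is large in terms of $\delta$. We write $\Phi=\Phi_{U,1+\delta}$.

Call $\nu$ \emph{certified} if it is $(1+\delta)$-regular and $\Lambda(\nu)\le\delta^2n/4$. A certified cell has $|m(\nu)|\le\delta\sqrt n$ by Fact~\ref{fact:mean}. For a pair $\nu,\nu'$ with means $m,m'$, and independent $x\sim\nu$ and $y\sim\nu'$, set
\[
t_0=m\cdot m',\qquad M(z)=\E e^{z\,x\cdot y},\qquad H(z)=M(z)\,e^{-t_0z-nz^2/2}.
\]

\subsection{Gaussian Approximation on Certified Cells}

\begin{lemma}[Gaussian Approximation]\label{lem:gauss}
If $\nu,\nu'$ are certified, then for every complex $z$ with $|z|\le\delta$,
\[
|H(z)-1|\le C\sqrt\delta\,n|z|^2e^{C\delta n|z|^2}.
\]
\end{lemma}

\begin{proof}
Put $X=x-m$ and $Y=y-m'$. Since $|x|^2=|y|^2=n$, both $|X|^2$ and $|Y|^2$ are always within $3\delta n$ of $n$.

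Let $\zeta=2z/(1+\sqrt{1+4z^2})$, so that $\zeta/(1-\zeta^2)=z$ and $\zeta=z+O(|z|^3)$. Fact~\ref{fact:mehler} gives
\[
e^{z(x\cdot y-t_0)}=(1-\zeta^2)^{n/2}e^{\zeta zn}\;\mathcal K_\zeta(X,Y)\,\varphi(X)\,\psi(Y),
\]
where
\[
\varphi(X)=e^{z\,m'\cdot X+\zeta z(|X|^2-n)/2},\qquad
\psi(Y)=e^{z\,m\cdot Y+\zeta z(|Y|^2-n)/2}.
\]
The scalar prefactor equals $\exp(nz^2/2+O(n|z|^4))$. Put $r=|\zeta|$, and let $X'$ be an independent copy of $X$. Cauchy--Schwarz applied to the Hermite series gives $|H(z)|\le e^{O(n|z|^4)}(T_\varphi T_\psi)^{1/2}$, where
\[
T_\varphi=\sum_\alpha r^{|\alpha|}\big|\E h_\alpha(X)\varphi(X)\big|^2
=\E\big[\mathcal K_r(X,X')\varphi(X)\overline{\varphi(X')}\big],
\]
and $T_\psi$ is defined in the same way.

Let $r'=r/(1-r^2)$ and $u=(\mathrm{Re}\,z)\,m'$, so that $|u|\le\delta|z|\sqrt n$. The bounds on $|X|^2$ imply
\[
0<\mathcal K_r(X,X')\le e^{r'X\cdot X'-n|z|^2/2+O(\delta n|z|^2)},
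\qquad
|\varphi(X)|\le e^{u\cdot X+O(\delta n|z|^2)}.
\]
Consequently,
\[
T_\varphi\le e^{-n|z|^2/2+O(\delta n|z|^2)}\;\E_{X'}\Big[e^{u\cdot X'}\,\E_Xe^{(r'X'+u)\cdot X}\Big].
\]
The vector $w=r'X'+u$ satisfies $|w|^2\le(1+O(\delta))n|z|^2$. Also $1+10|w|\le11\delta^{-1/2}e^{\delta|w|^2/2}$. By Lemma~\ref{lem:tails}, the inner expectation is therefore at most $11\delta^{-1/2}e^{n|z|^2/2+O(\delta n|z|^2)}$, and $\E e^{u\cdot X'}\le10e^{2|u|^2}$. The terms $n|z|^2/2$ cancel. The same argument bounds $T_\psi$, so
\begin{equation}\label{eq:H}
|H(z)|\le C\delta^{-1/2}e^{C\delta n|z|^2}\qquad(|z|\le\delta).
\end{equation}

We have $H(0)=1$ and $H'(0)=0$. Let $R=(\delta n)^{-1/2}\le\delta$. For $|z|\le R$, the maximum principle applied to $(H(z)-1)/z^2$ gives $|H(z)-1|\le C\delta^{-1/2}|z|^2/R^2=C\sqrt\delta\,n|z|^2$. For $R\le|z|\le\delta$, the claim follows from \eqref{eq:H}, because $\delta^{-1/2}\le\sqrt\delta\,n|z|^2$.
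\end{proof}

\begin{lemma}[Targets near the Center]\label{lem:center}
Let $\nu,\nu'$ be certified, each supported in a parity class. If $t$ is admissible and $|t-t_0|\le5\sqrt n$, then $\Pr[x\cdot y=t]\ge10^{-6}n^{-1/2}$.
\end{lemma}

\begin{proof}
Since $x\cdot y-t$ is a multiple of $4$,
\[
\Pr[x\cdot y=t]=\frac2\pi\int_{-\pi/4}^{\pi/4}M(i\theta)e^{-i\theta t}\,d\theta.
\]
The matrix $(e^{i\theta\,x\cdot y})_{x,y\in\cube}$ is the $n$-th tensor power of a normal $2\times2$ matrix with eigenvalues $2\cos\theta$ and $2i\sin\theta$. For $|\theta|\le\pi/4$, its operator norm is thus $(2\cos\theta)^n$. Moreover, $\sum_x\nu(x)^2\le2^{-n}e^{\Lambda(\nu)}$, and likewise for $\nu'$. Hence, for $\delta\le|\theta|\le\pi/4$,
\[
|M(i\theta)|\le e^{\delta^2n/4}\cos^n\theta\le e^{-\delta^2n/4}.
\]
For $|\theta|\le\delta$, write $M(i\theta)=e^{i\theta t_0-n\theta^2/2}H(i\theta)$. By Lemma~\ref{lem:gauss}, replacing $H$ by $1$ changes the integral by at most $C\sqrt\delta\int n\theta^2e^{-n\theta^2/4}d\theta=O(\sqrt{\delta/n})$. Thus
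\[
\Pr[x\cdot y=t]=\frac{4}{\sqrt{2\pi n}}\,e^{-(t-t_0)^2/(2n)}+O(\sqrt{\delta/n})+O(e^{-\delta^2n/4}).
\]
The first term exceeds $5\cdot10^{-6}n^{-1/2}$. The claim follows for small $\delta$ and large $n$.
\end{proof}

\subsection{Moving the Center}

Fix a target $t$. For a pair of distributions, let
\[
p(\nu,\nu')=\Pr[x\cdot y=t],\qquad\Delta(\nu,\nu')=t-m(\nu)\cdot m(\nu').
\]

\begin{lemma}[One Refinement Step]\label{lem:step}
Let $\nu,\nu'$ be certified, and suppose that $\Delta=\Delta(\nu,\nu')$ satisfies $|\Delta|>5\sqrt n$. There is a finitely-valued random pair $(\nu_1,\nu_1')$ of $(1+\delta)$-regular distributions, supported in $\supp\,\nu$ and $\supp\,\nu'$ respectively, such that:
\begin{enumerate}
\item[(i)] $p(\nu,\nu')\ge e^{-|\Delta|/\sqrt n}\,\E p(\nu_1,\nu_1')$.
\item[(ii)] $\E\Delta(\nu_1,\nu_1')^2\le\Delta^2-|\Delta|\sqrt n/2$.
\item[(iii)] $\E[\Phi(\nu_1)+\Phi(\nu_1')]\le\Phi(\nu)+\Phi(\nu')+C_1\sqrt n$, for an absolute constant $C_1$.
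\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be the sign of $\Delta$, let $\lambda=\sigma/\sqrt n$, and let $\tau=\tanh|\lambda|$. Define the tilted law
\[
Q(x,y)=\nu(x)\nu'(y)\,e^{\lambda x\cdot y}/M(\lambda).
\]
We have $e^{\lambda x_iy_i}=\cosh\lambda\,\big((1-\tau)+2\tau\mathbf 1\{y_i=\sigma x_i\}\big)$. Expanding the product over $i$ writes $Q$ as a mixture indexed by pairs $\omega=(J,\xi)$, where $J\subseteq[n]$ and $\xi\in\{\pm1\}^J$. The component of $\omega$ is $\nu_\omega\times\nu'_\omega$, where $\nu_\omega=\nu|\{x_J=\xi\}$ and $\nu'_\omega=\nu'|\{y_J=\sigma\xi\}$. Its weight is
\begin{equation}\label{eq:weight}
q(\omega)=q_0(\omega)\,4^{|J|}\,\nu(x_J=\xi)\,\nu'(y_J=\sigma\xi)\,\frac{\cosh^n\lambda}{M(\lambda)},
\qquad q_0(\omega)=(\tau/2)^{|J|}(1-\tau)^{n-|J|}.
\end{equation}
Note that $q_0$ is a probability distribution. Given $(x,y)$, each coordinate belongs to $J$ with probability at most $2\tau$, so $\E_q|J|\le2\sqrt n$.

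Draw $\omega\sim q$. Partition $\nu_\omega$ and $\nu'_\omega$ by Theorem~\ref{thm:part} with $P=U$ and $K=1+\delta$, and draw one cell of each independently. This defines $(\nu_1,\nu_1')$, and $\E[\nu_1\times\nu_1']=Q$.

\emph{Part (i).} We have $p(\nu,\nu')=M(\lambda)e^{-\lambda t}\,Q(x\cdot y=t)$. Jensen's inequality gives $M(\lambda)\ge e^{\lambda t_0}$, and $\lambda(t-t_0)=|\Delta|/\sqrt n$.

\emph{Part (ii).} By Lemma~\ref{lem:gauss}, $\ln H$ is analytic and $O(\sqrt\delta)$ on the disc $|z|\le3/\sqrt n$. Apply Cauchy's estimates at $\lambda$ to $\ln M(z)=t_0z+nz^2/2+\ln H(z)$. They give
\[
\sigma\big(\E_Q[x\cdot y]-t_0\big)\in[\sqrt n/2,\,2\sqrt n],\qquad\mathrm{Var}_Q(x\cdot y)\le2n.
\]
The center of $(\nu_1,\nu_1')$ is a conditional expectation of $x\cdot y$ under $Q$. Hence
\[
\E\Delta(\nu_1,\nu_1')^2\le\E_Q(t-x\cdot y)^2\le(|\Delta|-\sqrt n/2)^2+2n\le\Delta^2-|\Delta|\sqrt n/2.
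\]

\emph{Part (iii).} Partitioning does not increase the average potential, so it suffices to treat $(\nu_\omega,\nu'_\omega)$. By \eqref{eq:weight}, the expected increase in the sum of the two deficiencies is at most
\[
\E_q\ln\frac1{\nu(x_J=\xi)\,\nu'(y_J=\sigma\xi)}
=\E_q\ln\frac{q_0}q+\E_q|J|\ln4+\ln\frac{\cosh^n\lambda}{M(\lambda)}\le5\sqrt n.
\]
Here we used $\E_q\ln(q_0/q)\le0$, $\cosh^n\lambda\le e^{1/2}$, and $M(\lambda)\ge e^{\lambda t_0}\ge e^{-\sqrt n}$.

For the means, the density of $Q$ with respect to $\nu\times\nu'$ has second moment $M(2\lambda)/M(\lambda)^2=e\,H(2\lambda)/H(\lambda)^2\le3$. Cauchy--Schwarz and Lemma~\ref{lem:tails} give $|\E_Q[m\cdot(x-m)]|\le C|m|$. Therefore
\[
\E_q|m(\nu_\omega)|^2\ge|m|^2+2\E_Q[m\cdot(x-m)]\ge|m|^2-C\sqrt n.
\]
The same bound holds for $\nu'$, which proves (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\begin{proof}
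Partition $\nu$ and $\nu'$ with $P=U$ and $K=1+\delta$, and draw a pair of cells $(\nu_0,\nu_0')$ independently. Write $\Delta_j=\Delta(\nu_j,\nu_j')$. As long as both cells are certified and $|\Delta_j|>5\sqrt n$, apply Lemma~\ref{lem:step} to obtain the next pair. Let $N$ be the time at which the process stops, and let $S=\sum_{j<N}|\Delta_j|/\sqrt n$. Supports only shrink, so $t$ remains admissible.

By Jensen's inequality, $\E\Delta_0^2\le V$. Summing part (ii) of the lemma over the steps gives $\E S\le2V/n$. Part (ii) also shows that each step decreases $|\Delta_j|$ by at least $\sqrt n/4$ in conditional expectation. Hence $\E N\le4\sqrt{V/n}\le4c_0\sqrt n$, and $N$ is almost surely finite.

The potential is nonnegative by \eqref{eq:potential}. Part (iii) and Fatou's lemma therefore give
\[
\E[\Phi(\nu_N)+\Phi(\nu_N')]\le2c_0n+C_1\sqrt n\,\E N\le(2+4C_1)c_0n.
\]
By \eqref{eq:potential} and Markov's inequality, the probability that one of the final cells is not certified is at most $8(2+4C_1)c_0/\delta^3$. This is at most $1/4$ for small $c_0$. Also $\Pr[S>8V/n]\le1/4$.

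So, with probability at least $1/2$, both final cells are certified, $|\Delta_N|\le5\sqrt n$, and $S\le8V/n$. Iterating part (i) and applying Lemma~\ref{lem:center}, we conclude that
\[
p(\nu,\nu')\ge\E\big[e^{-S}p(\nu_N,\nu_N')\big]\ge\tfrac12\cdot10^{-6}\,n^{-1/2}e^{-8V/n}.\qedhere
\]
\end{proof}

\section{From Pairs to Cliques}\label{sec:clique}

We now impose all pairwise constraints at once. The constant $c_0$ is that of Theorem~\ref{thm:local}.

\begin{lemma}[Cliques across Regular Cells]\label{lem:clique}
There is an absolute constant $c_1\in(0,c_0)$ such that the following holds. Let $2\le k\le c_1\sqrt{n/\ln n}$ and $t\equiv n\pmod4$. Let $\nu_1,\dots,\nu_k$ be $2$-regular distributions, not necessarily distinct, that are supported in a common parity class and have deficiency at most $c_0n/2$. Suppose that their means satisfy
\[
|m_i\cdot m_j-t|\le c_1n/k\qquad(i\ne j).
\]
Then there are points $x_i\in\supp\,\nu_i$ with $x_i\cdot x_j=t$ for all $i\ne j$.
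\end{lemma}

\begin{proof}
Put $a=c_1n/k$. We first restrict each cell to a thin slab along the means:
\[
E_i^0=\{x\in\supp\,\nu_i:\ |m_j\cdot(x-m_i)|\le3\sqrt{n\ln n}\ \text{ for all }j\}.
\]
Lemma~\ref{lem:tails} and a union bound give $\nu_i(E_i^0)\ge1/2$.

Let $i\ne j$, and let $F_i\subseteq E_i^0$ and $F_j\subseteq E_j^0$ satisfy $\nu_i(F_i),\nu_j(F_j)\ge e^{-a}$. Draw $x\sim\nu_i|F_i$ and $y\sim\nu_j|F_j$ independently. We have
\[
x\cdot y-t=(m_i\cdot m_j-t)+m_j\cdot(x-m_i)+m_i\cdot(y-m_j)+(x-m_i)\cdot(y-m_j).
\]
Lemma~\ref{lem:second} therefore gives $\E(x\cdot y-t)^2\le C(a^2+n\ln n)$. This is at most $(c_0n)^2$ for small $c_1$, and both deficiencies are at most $c_0n/2+a\le c_0n$. By Theorem~\ref{thm:local}, there is an absolute constant $C_2$ such that
\begin{equation}\label{eq:pair}
\Pr[x\cdot y=t]\ge e^{-B},\qquad B=C_2(a^2/n+\ln n).
\end{equation}
We have $ka^2/n=c_1a$ and $\ln(2k)\le k\ln n\le c_1a$. Thus, for small $c_1$,
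\begin{equation}\label{eq:budget}
kB+\ln(2k)\le(2C_2+1)c_1a\le a.
\end{equation}

We choose the points in order. Suppose that $x_1,\dots,x_{j-1}$ have been chosen, and that for each $i\ge j$ the set
\[
E_i=\{x\in E_i^0:\ x\cdot x_l=t\text{ for all }l<j\}
\]
satisfies $\nu_i(E_i)\ge e^{-(j-1)B}/2$. For $i>j$, let $F^{(i)}$ be the set of $x\in E_j$ for which $\Pr_{y\sim\nu_i|E_i}[x\cdot y=t]<e^{-B}$.

If $\nu_j(F^{(i)})\ge\nu_j(E_j)/k$, then $\nu_j(F^{(i)})\ge e^{-a}$ by \eqref{eq:budget}. The pair of sets $F^{(i)},E_i$ would then contradict \eqref{eq:pair}. Hence the sets $F^{(i)}$ do not cover $E_j$. Choosing $x_j\in E_j$ outside their union maintains the hypothesis for $j+1$.
\end{proof}

Both of the following applications use $k$ copies of a single cell.

\begin{proof}[Proof of Theorem~\ref{thm:sunflower}]
Identify sets with points of $\cube$. For small $\gamma$, the sets of some fixed size in the family form a set of density at least $e^{-c_0n/4}$, and they lie in one parity class. By Theorem~\ref{thm:part}(i), they support a $2$-regular $\nu$ with $\Lambda(\nu)\le c_0n/2$.

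Choose $t\equiv n\pmod4$ within $2$ of $|m(\nu)|^2$. Then $t\le c_0n+2<n$. Lemma~\ref{lem:clique}, with every $\nu_i=\nu$, gives $k$ points with pairwise inner products $t$. They are distinct because $t<n$. The corresponding sets have equal sizes and equal pairwise symmetric differences, so their pairwise intersections have equal sizes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $n'=4\lfloor n/4\rfloor$. Embed $\{\pm1\}^{n'}/\sqrt{n'}$ in $\mathbb S^{n-1}$ and apply a uniformly random rotation. For some rotation, the given set contains at least an $e^{-\gamma n/k}$ fraction of these points. Pass to a parity class and apply Theorem~\ref{thm:part}(i). This gives a $2$-regular $\nu$ with $\Lambda(\nu)\le2\gamma n/k+2$, and hence $|m(\nu)|^2\le4\gamma n/k+4$. For small $\gamma$, Lemma~\ref{lem:clique} applies in dimension $n'$ with $t=0$ and every $\nu_i=\nu$.
\end{proof}

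\section{Prescribing the Side Length}\label{sec:tune}

It remains to produce cells whose pairwise centers are close to a given $t$.

\subsection{Lengthening the Mean without Overshooting}

We first show that a cell of small deficiency can be pushed in most directions.

\begin{lemma}[Most Directions Are Available]\label{lem:push}
Let $\nu$ be supported in a parity class, with $\Lambda(\nu)\le c_0n$, and let $\ln n\le\beta\le c_0^2n/4$. Then at least three quarters of the vectors $b\in\cube$ satisfy
\[
\Pr_{x\sim\nu}[b\cdot x\ge\sqrt{\beta n}]\ge e^{-33\beta}.
\]
\end{lemma}

\begin{proof}
Otherwise, the violating vectors contain a subset of a parity class of density at least $1/8$. Let $b$ be uniform on this subset and independent of $x$. Then $\E(b\cdot x)^2\le8n$. Take an admissible $t\in[\sqrt{\beta n},\sqrt{\beta n}+4)$. We have $\E(b\cdot x-t)^2\le16n+2t^2\le4\beta n\le(c_0n)^2$. Theorem~\ref{thm:local} gives
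\[
\Pr[b\cdot x=t]\ge c_0n^{-1/2}e^{-32\beta}\ge e^{-33\beta},
\]
which is a contradiction.
\end{proof}

In the next lemma, the coefficient of $\beta$ in the upper bound does not depend on $K$. This is the purpose of the inner partition.

\begin{lemma}[Controlled Increment]\label{lem:increment}
Let $2\le K\le n$, $K'\ge K$, and $\ln n\le\beta\le c_0^2n/4$. Let $\nu$ be $K$-regular and supported in a parity class, with $\Lambda(\nu)\le c_0n/10$. Then there is a $K'$-regular $\rho$, supported in $\supp\,\nu$, such that $\Lambda(\rho)\le\Lambda(\nu)+33\beta+n/(2K')+3$ and
\[
\frac\beta4-10\sqrt{Kn}\ \le\ |m(\rho)|^2-|m(\nu)|^2\ \le\ 264\beta+\frac{4Kn}{K'}+30\sqrt{Kn}.
\]
\end{lemma}

\begin{proof}
Write $m=m(\nu)$ and $a=n/(2K')$.

\emph{Freezing the direction of the mean.} Let $\nu^\circ$ be $\nu$ conditioned on the slab $\{|m\cdot(x-m)|\le5\sqrt{Kn}\}$. Lemma~\ref{lem:tails} and Chebyshev's inequality give $\nu^\circ\le2\nu$. Every $\rho$ supported in this slab satisfies
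\begin{equation}\label{eq:pythagoras}
\Big|\,|m(\rho)|^2-|m|^2-|m(\rho)-m|^2\Big|\le10\sqrt{Kn}.
\end{equation}

\emph{Pushing the inner cells.} By Theorem~\ref{thm:part}(i), write $\nu^\circ=\sum_ip_i\nu_i$, where the $\nu_i$ are $2$-regular with means $m_i$ and $\sum_ip_i\Lambda(\nu_i)\le c_0n/4$. The cells of deficiency at most $c_0n$ have total weight at least $3/4$.

For $b\in\cube$, let $E=\{x:b\cdot x\ge\sqrt{\beta n}\}$, and let $I$ be the set of indices with $\nu_i(E)\ge e^{-33\beta}$. For uniform $b$, Lemma~\ref{lem:push} shows that $I$ has expected weight at least $9/16$. Also $\Pr[|b\cdot m|>3\sqrt n]\le1/9$. We can therefore fix $b$ such that $|b\cdot m|\le3\sqrt n$ and $I$ has weight at least $1/4$.

Let $\tilde p_i\le4p_i$ be the weights $p_i$, $i\in I$, normalized to sum to one. Define
\[
\tilde\nu=\sum_{i\in I}\tilde p_i\,(\nu_i|E)\le8e^{33\beta}\nu.
\]
By Theorem~\ref{thm:part}(ii), there is a $K'$-regular $\rho\le e^a\tilde\nu$. It satisfies the stated bound on the deficiency.

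\emph{Lower bound.} Since $\rho$ is supported in $E$, we have $b\cdot(m(\rho)-m)\ge\sqrt{\beta n}-3\sqrt n\ge\sqrt{\beta n}/2$. Hence $|m(\rho)-m|^2\ge\beta/4$.

\emph{Upper bound.} Write $\rho=g\tilde\nu$ with $0\le g\le e^a$. Then $\rho=\sum_ip_i'\rho_i$, where $p_i'\rho_i=g\,\tilde p_i\,(\nu_i|E)$ and we omit indices with $p_i'=0$. These weights and components satisfy
\[
p_i'\le e^a\tilde p_i,\qquad\rho_i\le e^{a+33\beta}\,(\tilde p_i/p_i')\,\nu_i.
\]
Let $\bar m=\sum_ip_i'm_i$. Use convexity, the regularity of each $\nu_i$, and $\sum_ip_i'\ln(\tilde p_i/p_i')\le0$. This gives
\[
|m(\rho)-\bar m|^2\le\sum_ip_i'|m(\rho_i)-m_i|^2\le4(1+a+33\beta).
\]
The vector $\bar m$ is the mean of $\sum_ip_i'\nu_i$, which is at most $8e^a\nu$. The regularity of $\nu$ thus gives $|\bar m-m|^2\le2K(4+a)$. Combining the two estimates,
\[
|m(\rho)-m|^2\le8(1+a+33\beta)+4K(4+a)\le264\beta+8Ka+20K.
\]
Since $K\le\sqrt{Kn}$, both bounds in the lemma follow from \eqref{eq:pythagoras}.
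\end{proof}

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $\eps=c_1/(2k)$, $R=100/\eps$, and $K_j=2R^j$. We take $c$ sufficiently small in terms of $c_0$ and $c_1$. Since $\ln k\le c\sqrt{\ln n}$, for large $n$ we have $1/\eps\le n^{1/100}$ and
\begin{equation}\label{eq:K}
K_j\le\sqrt n\qquad\text{whenever }j\le1+10^4\ln(1/\eps).
\end{equation}

\emph{The initial cell.} Restrict the given set to a parity class, so that its density is at least $e^{-L}$ with $L=c(t+n/k)+1$. By Theorem~\ref{thm:part}(i), it supports a $2$-regular $\nu_0$ with $\Lambda(\nu_0)\le2L$. Then $|m(\nu_0)|^2\le4L\le t+\eps n$.

\emph{Approaching the target.} Let $G_j=t-|m(\nu_j)|^2$. While $G_j>\eps n$, obtain $\nu_{j+1}$ from Lemma~\ref{lem:increment} with $K=K_j$, $K'=K_{j+1}$, and $\beta=G_j/1000$. We claim that every such step is valid and satisfies
\begin{equation}\label{eq:progress}
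G_j/2\le G_{j+1}\le(1-10^{-4})G_j,\qquad\Lambda(\nu_{j+1})\le\Lambda(\nu_j)+G_j.
\end{equation}

Assume this for all earlier steps. Then $\eps n<G_j\le(1-10^{-4})^jt$, so $j\le10^4\ln(1/\eps)$ and \eqref{eq:K} applies. Also
\[
\Lambda(\nu_j)\le2L+10^4t\le c_0n/10,\qquad\ln n\le\eps n/1000\le\beta\le t/1000\le c_0^2n/4.
\]
So the lemma applies. We have $\sqrt{K_jn}\le n^{3/4}\le10^{-5}G_j$ and $4n/R\le G_j/25$. Hence the squared norm of the mean increases by at least $G_j/4000-G_j/10^4\ge G_j/10^4$ and by at most $G_j/2$. The deficiency increases by at most $0.033\,G_j+n/(2R)+3\le G_j$. This proves \eqref{eq:progress}.

The process therefore stops at a distribution $\nu$, supported in the given set, that is $K$-regular with $K\le\sqrt n$. It satisfies $\Lambda(\nu)\le c_0n/10$, and its mean $m$ satisfies $\big||m|^2-t\big|\le\eps n$.

\emph{Selecting $k$ cells.} Partition $\nu$ into $2$-regular cells by Theorem~\ref{thm:part}(i). The cells of deficiency at most $c_0n/2$ have total weight at least $1/2$. Draw $k$ of these cells independently, with probabilities proportional to their weights, and let $m_1,\dots,m_k$ be their means. For every fixed $v$, Jensen's inequality and Lemma~\ref{lem:tails} give
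\[
\E\big(v\cdot(m_i-m)\big)^2\le2\E_{x\sim\nu}\big(v\cdot(x-m)\big)^2\le22K|v|^2.
\]
For $i\ne j$, write $m_i\cdot m_j-|m|^2=m_j\cdot(m_i-m)+m\cdot(m_j-m)$. This quantity has second moment at most $88Kn$. Summing over pairs, we find a choice of cells for which all these differences are at most $7k\sqrt{Kn}\le\eps n$ in absolute value.

For this choice, $|m_i\cdot m_j-t|\le2\eps n=c_1n/k$ for all $i\ne j$. Lemma~\ref{lem:clique} now gives the required points, and they are distinct because $t<n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
Let $c$ be as in Theorem~\ref{thm:density}, and choose $t\equiv n\pmod4$ with $cn/2\le t\le cn$. In the scaled cube $\cube/\sqrt{2(n-t)}$, two points are at distance $1$ exactly when the corresponding sign vectors have inner product $t$.

Color $\R^n$ with at most $e^{c^2n/2}$ colors. Some color class has density at least $e^{-c^2n/2}\ge e^{-c(t+n/k)}$ in this finite set. By Theorem~\ref{thm:density}, that class contains $k$ points at pairwise distance $1$. The theorem follows with $\gamma=\min\{c,c^2/2\}$.
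\end{proof}

\end{document}
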